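\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^1}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tD}{\widetilde{D}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inte}{int}

\title[Common nodal structures and the Schiffer problem]{On common nodal structures of scattered plane waves and the Schiffer problem for convex obstacles}
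\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the set on which the total fields of several plane waves, scattered by a convex sound-soft obstacle in the plane, vanish simultaneously. The basic tool is a monotonicity formula that bounds the oscillation of a far-field pattern by the oscillation of the wave on a circle centred in the obstacle. It implies that common zeros keep away from the obstacle and, together with the conservation of energy flux, that no convex common nodal curve can surround it. These findings solve the Schiffer problem with finitely many incident waves for planar convex obstacles: there is an absolute integer $N_0$ such that the far-field patterns of $N_0$ equally spaced plane waves, at one arbitrary wavenumber, distinguish any two convex sound-soft obstacles. Nothing is assumed about size, position or smoothness. Moreover, two opposite plane waves determine a convex obstacle of known area among all connected Lipschitz obstacles.
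\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A plane wave $u^i=e^{\ii kx\cdot\bd}$, with wavenumber $k>0$ and direction $\bd\in\Sp$, that meets a sound-soft obstacle $D\subset\R^2$ produces the total field $u(\cdot,\bd)=u^i+u^s$ determined by
\begin{equation}\label{eq:scat}
\Delta u+k^2u=0\ \text{ in } D^e:=\R^2\setminus D,\qquad u=0\ \text{ on }\partial D,\qquad \lim_{r\to\infty}r^{1/2}(\partial_ru^s-\ii ku^s)=0,
\end{equation}
where $r=|x|$. A solution that satisfies the last condition is called radiating. Every radiating solution $v$ behaves like $e^{\ii kr}r^{-1/2}v_\infty(x/r)$ at infinity, and $v_\infty$ is its far-field pattern \cite{CK}. We write $u_\infty(\cdot,\bd)$ for the far-field pattern of $u^s$. The Schiffer problem asks whether $D$ is determined by one such pattern, or at least by a fixed finite number of them, at a fixed $k$.

Schiffer showed that infinitely many directions suffice \cite{LP}. Colton and Sleeman \cite{CS} showed that finitely many suffice if the obstacle is known to lie in a disc of radius $R$. Their argument counts Dirichlet eigenvalues, and the number of waves it needs grows like $(kR)^2$. The refinements in \cite{Gi,Ik,SU} also rest on an a priori restriction of the region in which two obstacles may differ. Without such a restriction, uniqueness is known for special boundaries: balls \cite{LiuC}, nowhere analytic boundaries \cite{HNS}, and polygons and polyhedra \cite{AR,CY,LZ}. For curved convex obstacles, the closest result known to us is that of Ramm \cite{Ra05}, which concerns strictly convex obstacles with smooth but non-analytic boundary. Liu \cite{LiuH} proved that a fixed pair of obstacles is distinguished almost surely by a random incident wave; the exceptional waves then depend on the pair. A single-wave theorem for general obstacles in $\R^3$ was announced in \cite{Ra16}, but the later survey \cite{CK18} treats the question as open.

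Our starting point is the work of Cao, Diao, Liu and Zou \cite{CDLZ}. They related the angle between two nodal (or generalized singular) lines of a Laplacian eigenfunction to its vanishing order at the intersection. From this they recovered the convex hull of certain polygonal obstacles from two far-field patterns; see \cite{DLT} for recent developments. They also singled out uniqueness from finitely many far-field patterns as the basic open question. The nodal sets in their analysis are straight. For general convex obstacles the nodal sets that arise are analytic curves, across which there is no pointwise reflection principle, and these curves need not have any corner.

\subsection{Motivation and discussion of the main findings}
The results are phrased in terms of the following notions.

\begin{definition}
An \emph{obstacle} is the closure of a bounded connected Lipschitz domain in $\R^2$ with connected complement. In particular, every compact convex set with nonempty interior is a \emph{convex obstacle}.
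\end{definition}

\begin{definition}
A set $\cA\subset\Sp$ is \emph{$\delta$-dense} if it meets every closed arc of length $\delta$. Thus $N$ equally spaced directions form a $2\pi/N$-dense set.
\end{definition}

\begin{definition}
The \emph{common nodal set} of an obstacle $D$ for the directions in $\cA$ is
\[
\cN_\cA(D)=\{x\in D^e;\ u(x,\bd)=0\text{ for all }\bd\in\cA\}.
\]
\end{definition}

If a second obstacle has the same far-field patterns as $D$ for all $\bd\in\cA$, then the part of its boundary that sticks out of $D$ belongs to $\cN_\cA(D)$. A simple example shows what can be expected of this set. For the half-plane $\{x_2\le0\}$ and a downward direction $\bd=(d_1,d_2)$, the total field is
\begin{equation}\label{eq:half}
u(x,\bd)=2\ii\,e^{\ii kd_1x_1}\sin(kd_2x_2),
\end{equation}
and for the other directions it is zero. The line $x_2=h$ is a common nodal line as soon as $khd_2\in\pi\mathbb Z$ for all downward $\bd\in\cA$. For a $\delta$-dense set this forces $kh$ to be at least of order $1/\delta$. On the other hand, it does happen for some $\delta$-dense sets, however small $\delta$ is. So one may hope to exclude common zeros near the obstacle by a local argument, whereas distant nodal curves can only be excluded by a global one. We carry out both steps, with the following outcome (Theorems~\ref{thm:main} and~\ref{thm:two}).

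\smallskip
\begin{itemize}
\item \emph{There is an absolute constant $\delta_0>0$ such that, for every $k>0$ and every $\delta_0$-dense set $\cA$, two convex obstacles with the same far-field patterns for all $\bd\in\cA$ coincide.}
\item \emph{If a convex obstacle and an arbitrary obstacle have the same far-field patterns for two opposite directions, then one of them contains the other.}
\end{itemize}
\smallskip

\noindent To our knowledge, the first statement is the first uniqueness theorem for all convex obstacles in which the number of incident waves depends neither on the obstacle nor on the wavenumber. The constant $\delta_0$ is obtained by compactness, and we do not compute it.

The proofs rest on a monotonicity formula for a radiating wave divided by a Hankel function. By reciprocity, it shows that the field near a convex obstacle is an $H^1$ function of the incident direction, with bounds that do not depend on the obstacle. Wirtinger's inequality then prevents too many fields from vanishing at one point. The embedding $H^1(\Sp)\subset C(\Sp)$ turns estimates averaged over directions into estimates for each single plane wave. These estimates show that a distant convex nodal curve would enclose a channel whose walls are locally flat and parallel. The energy flux along such a channel is constant, and yet one plane wave would drive it clockwise at one place and anticlockwise at another.

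The multipliers we use belong to the tradition of Rellich and of Morawetz and Ludwig \cite{ML}; see \cite{CM,PV} for the resolvent estimates they give. The weight in our formula is a time-harmonic counterpart of the endpoint case of the $r^p$-method of Dafermos and Rodnianski \cite{DR}. Comparing oscillations on concentric circles is in the spirit of Almgren's frequency function \cite{GL}.

Section~\ref{sec:mono} contains the monotonicity formula and the uniform estimates. The theorems on common nodal sets are stated in Section~\ref{sec:nodal} and proved in Sections~\ref{sec:near} and~\ref{sec:far}. Section~\ref{sec:inv} applies them to the inverse obstacle problem.

\section{Convexity and angular frequency: a monotonicity formula and uniform estimates}\label{sec:mono}

In this section $D$ is a convex obstacle with $0\in D$, and $\nu$ is its exterior unit normal, so that $x\cdot\nu\ge0$ on $\partial D$. Moving the origin only multiplies $u(\cdot,\bd)$ by a constant of modulus one. Fields that vanish on $\partial D$ are extended by zero to $D$, and $u^s=u-u^i$ is then defined on $\R^2$. We use polar coordinates $(r,\theta)$, write $B_a$ for the open disc of radius $a$ about the origin, and write $v(r)$ for the function $\theta\mapsto v(r,\theta)$. Functions on $\Sp$ are regarded as functions of the angle, a prime denotes their derivative, and $\|\cdot\|$ without a subscript is the norm of $L^2(0,2\pi)$.

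We recall three standard facts. First, let $v$ be an $H^1$ function on a bounded Lipschitz domain, with $\Delta v\in L^2$ and with boundary trace in $H^1$. Then $\nabla v$ has boundary values in $L^2$ \cite[Theorem 4.24]{Mc}. Moreover $v$ is a limit of functions smooth up to the boundary, with convergence of $v$ in $H^1$, of $\Delta v$ in $L^2$, and of $\nabla v$ in $L^2$ of the boundary \cite{CD}. Hence the divergence identities below may be integrated as in the smooth case.

Second, if $v$ solves the Helmholtz equation outside $D$ near the support of a cutoff function $\chi$ and vanishes on $\partial D$, then we have Caccioppoli's inequality
\begin{equation}\label{eq:cacc}
\int\chi^2|\nabla v|^2\dd x\le\int\big(4|\nabla\chi|^2+2k^2\chi^2\big)|v|^2\dd x .
\end{equation}

Third, let $v$ be radiating and vanish on $\partial D$, and put $\gamma=e^{\ii\pi/4}/\sqrt{8\pi k}$. Green's formula gives the reciprocity relations (cf.\ \cite{CK})
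\begin{align}
v_\infty(-\bd)&=\gamma\int_{D^e} f\,u(\cdot,\bd)\dd x &&\text{if }\Delta v+k^2v=-f\text{ in }D^e,\label{eq:rec1}\\
v_\infty(-\bd)&=\gamma\int_{\partial B_a}\big(v\,\partial_ru(\cdot,\bd)-u(\cdot,\bd)\,\partial_rv\big)\dd s&&\text{if }\Delta v+k^2v=0\text{ outside }D\cup\overline{B_a}.\label{eq:rec2}
\end{align}
In \eqref{eq:rec1}, $f$ is a compactly supported $L^2$ function or a point mass.

The two results of this section are the following. We write $H_\mu$ for the Hankel function of the first kind of order $\mu$.

\begin{theorem}\label{thm:mono}
Let $a>0$ and $\mu\ge\frac12$. Let $v$ be a radiating solution of $\Delta v+k^2v=0$ outside $D\cup\overline{B_a}$, with locally finite energy, such that $v=0$ on $\partial D$ and $v(a)\in H^1(\Sp)$. Put $\psi=v/H_\mu(kr)$ and $\Psi=\lim_{r\to\infty}\psi(r)$, which is a nonzero constant times $v_\infty$. Then
\begin{multline}\label{eq:mono}
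\|\Psi'\|^2-\mu^2\|\Psi\|^2+2\int_a^\infty r\|\psi_r(r)\|^2\dd r+\int_{\partial D\setminus\overline{B_a}}(x\cdot\nu)|\partial_\nu\psi|^2\dd s\\
\le\|\psi_\theta(a)\|^2-\mu^2\|\psi(a)\|^2-a^2\|\psi_r(a)\|^2 .
\end{multline}
In particular, $\|v_\infty'\|\ge\mu\|v_\infty\|$ implies $\|v_\theta(a)\|\ge\mu\|v(a)\|$.
\end{theorem}

\begin{theorem}\label{thm:unif}
Let $k=1$. There is an absolute constant $C$ such that, for all $h\ge1$ and all $\bd\in\Sp$,
\begin{equation}\label{eq:loc}
\|u(\cdot,\bd)\|_{H^1(B_h)}\le Ch .
\end{equation}
If, in addition, $D$ contains the segment with endpoints $\pm L\tau$, where $\tau\in\Sp$ and $L\ge1$, then
\begin{equation}\label{eq:chord}
\|\partial_\tau u(\cdot,\bd)-\ii(\tau\cdot\bd)\,u(\cdot,\bd)\|_{L^2(B_h)}\le Ch\,(h/L)^{1/2}.
\end{equation}
\end{theorem}

The point of \eqref{eq:loc} is that $D$ may be much larger than $B_h$. Estimate \eqref{eq:chord} says that near the middle of a long chord the field has almost the same tangential frequency as the incident wave, as it does exactly in \eqref{eq:half}.

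\begin{proof}[Proof of Theorem~\ref{thm:mono}]
Put $H(r)=H_\mu(kr)$. This function has no zeros, and $r|H(r)|^2$ is nonincreasing for $\mu\ge\frac12$ \cite[\S13.74]{Wa}. Hence $\Re(H_r/H)\le-1/(2r)$. By Bessel's equation,
\begin{equation}\label{eq:psi}
\Delta\psi+2\frac{H_r}{H}\psi_r+\frac{\mu^2}{r^2}\psi=0 .
\end{equation}
The vector field
\[
Q=|\nabla\psi|^2x-2\Re\big((x\cdot\nabla\bar\psi)\nabla\psi\big)-\mu^2|\psi|^2\frac{x}{r^2}
\]
therefore satisfies
\[
\dv Q=-2\Re\Big(r\bar\psi_r\Big(\Delta\psi+\frac{\mu^2}{r^2}\psi\Big)\Big)=4r\,\Re\frac{H_r}{H}\,|\psi_r|^2\le-2|\psi_r|^2 .
\]
The set $D\cup\overline{B_a}$ is star-shaped with respect to a disc, so its boundary is Lipschitz. We integrate over $B_R\setminus(D\cup\overline{B_a})$ for large $R$. On $\partial D$ we have $Q\cdot\nu=-(x\cdot\nu)|\partial_\nu\psi|^2$. The flux of $Q$ through the circle of radius $r$ is
\[
\|\psi_\theta(r)\|^2-\mu^2\|\psi(r)\|^2-r^2\|\psi_r(r)\|^2 .
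\]
By the asymptotic expansion of radiating solutions, $\psi\to\Psi$, $\psi_\theta\to\Psi'$ and $\psi_r=O(r^{-2})$ uniformly as $r\to\infty$. Letting $R\to\infty$ gives \eqref{eq:mono}.
\end{proof}

For Theorem~\ref{thm:unif} we first estimate the fields of sources. In the rest of this section $k=1$ and all constants are absolute.

\begin{lemma}\label{lem:source}
Let $h\ge1$ and $f\in L^2(B_h\setminus D)$. Let $v$ be the radiating solution of $\Delta v+v=-f$ in $D^e$ with $v=0$ on $\partial D$. Then
\[
\|v_\infty\|^2\le Ch\|f\|_{L^2}^2,\qquad
\|v_\infty'\|^2+\int_{\partial D}(1+r)(x\cdot\nu)|\partial_\nu v|^2\dd s\le Ch^3\|f\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
Put $Mv=r(v_r-\ii v)+\frac12v$. The identity of Morawetz and Ludwig \cite{ML} reads
\[
2\Re\big(\overline{Mv}\,(\Delta v+v)\big)=\dv\Big(2\Re(\overline{Mv}\,\nabla v)+(|v|^2-|\nabla v|^2)x\Big)-\Big|\nabla v-\ii\frac xr v\Big|^2 .
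\]
The radial component of the vector field on the right is $O(r^{-2})$, so there is no flux at infinity. With $X=\|\nabla v-\ii xv/r\|_{L^2(D^e)}$ and $Y=\|v\|_{L^2(B_{2h})}$ we obtain
\begin{equation}\label{eq:ML}
X^2+\int_{\partial D}(x\cdot\nu)|\partial_\nu v|^2\dd s=2\Re\int f\,\overline{Mv}\dd x\le\|f\|_{L^2}(2hX+Y).
\end{equation}
For almost every $\rho$, Green's formula gives $\Im\int_{\partial B_\rho}\bar vv_r\dd s=-\Im\int_{B_\rho}\bar vf\dd x$. Letting $\rho\to\infty$ gives $\|v_\infty\|^2\le\|f\|_{L^2}Y$. The same formula shows that
\[
\int_{\partial B_\rho}|v|^2\dd s\le\|f\|_{L^2}Y+\int_{\partial B_\rho}|v|\,|v_r-\ii v|\dd s .
\]
Integrating over $0<\rho<2h$, we find $Y\le2h\|f\|_{L^2}+X$. Together with \eqref{eq:ML}, this yields
\begin{equation}\label{eq:res}
\|v\|_{H^1(B_{2h})}^2+\int_{\partial D}(x\cdot\nu)|\partial_\nu v|^2\dd s\le Ch^2\|f\|_{L^2}^2,
\end{equation}
and the first assertion follows.

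By \eqref{eq:res}, there is $a\in(h,2h)$ with $v(a)\in H^1(\Sp)$ and $a\|v_\theta(a)\|^2\le Ch^3\|f\|_{L^2}^2$. Apply Theorem~\ref{thm:mono} with $\mu=\frac12$, for which $\psi$ is a constant multiple of $r^{1/2}e^{-\ii r}v$. We get
\[
\|v_\infty'\|^2+\int_{\partial D\setminus\overline{B_a}}r(x\cdot\nu)|\partial_\nu v|^2\dd s\le\tfrac14\|v_\infty\|^2+a\|v_\theta(a)\|^2\le Ch^3\|f\|_{L^2}^2 .
\]
The part of $\partial D$ in $\overline{B_a}$ is covered by \eqref{eq:res}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unif}]
We use the elementary inequality
\begin{equation}\label{eq:sob}
\sup|F|^2\le C\|F\|\big(\|F\|+\|F'\|\big),\qquad F\in H^1(\Sp).
\end{equation}
Let $f$ and $v$ be as in Lemma~\ref{lem:source}, and put $F(\bd)=\int fu(\cdot,\bd)\dd x$. By \eqref{eq:rec1} and the lemma, $\|F\|\le Ch^{1/2}\|f\|_{L^2}$ and $\|F'\|\le Ch^{3/2}\|f\|_{L^2}$. Hence $|F(\bd)|\le Ch\|f\|_{L^2}$ for every $\bd$. Since $f$ and $h$ are arbitrary, \eqref{eq:loc} follows by duality and \eqref{eq:cacc}.

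For $g\in C^\infty(\Sp)$ put $u[g]=\int_{\Sp}g(\bd)u(\cdot,\bd)\dd s(\bd)$. The bounds for $F$ and $F'$, duality and \eqref{eq:cacc} also give
\begin{equation}\label{eq:herg}
\|u[g]\|_{H^1(B_h)}\le Ch^{1/2}\|g\|,\qquad\|u[g']\|_{H^1(B_h)}\le Ch^{3/2}\|g\|\qquad(h\ge1).
\end{equation}
Let $U=u[g]$ and $\rho=(1+r^2)^{1/2}$. In $D^e$ we have the Morawetz identity
\begin{multline*}
\dv\Big(\Re\big((2\nabla\rho\cdot\nabla\bar U+\Delta\rho\,\bar U)\nabla U\big)+(|U|^2-|\nabla U|^2)\nabla\rho-\tfrac12|U|^2\nabla\Delta\rho\Big)\\
=2\nabla^2\rho\,(\nabla U,\nabla\bar U)-\tfrac12(\Delta^2\rho)|U|^2 .
\end{multline*}
Here $\nabla^2\rho\ge0$ and $|\Delta^2\rho|\le C\rho^{-3}$. By \eqref{eq:herg}, $\int\rho^{-3}|U|^2\dd x\le C\|g\|^2$, and there are arbitrarily large $R$ with $\int_{\partial B_R}(|U|^2+|\nabla U|^2)\dd s\le C\|g\|^2$. Integration over $B_R\setminus D$ gives
\begin{equation}\label{eq:mor}
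\int_{\partial D}\frac{x\cdot\nu}{1+r}\,|\partial_\nu U|^2\dd s\le C\|g\|^2 .
\end{equation}

Now let $Z(\cdot,\bd)=\partial_\tau u(\cdot,\bd)-\ii(\tau\cdot\bd)u(\cdot,\bd)$, which up to sign is the domain derivative of $u$ under translations \cite{Ki}. Define $Z[g]$ in the same way as $u[g]$, and put $E(\bd)=\int fZ(\cdot,\bd)\dd x$. The incident wave drops out of $Z$. Thus $Z[g]$ is radiating, with boundary values $(\tau\cdot\nu)\partial_\nu U$, and Green's formula gives
\begin{equation}\label{eq:green}
\int_{\Sp}gE\dd s=\int_{D^e}fZ[g]\dd x=\int_{\partial D}(\tau\cdot\nu)\,\partial_\nu U\,\partial_\nu v\dd s .
\end{equation}
To justify this on a Lipschitz boundary, one replaces the field $\partial_\tau U\nabla v-v\nabla\partial_\tau U$ in Green's formula by $\partial_\tau U\nabla v+\partial_\tau v\nabla U-(\nabla U\cdot\nabla v-Uv)\tau$. The second field contains only first derivatives, and the two differ by a curl.

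Since $\pm L\tau\in D$, we have $(x\mp L\tau)\cdot\nu\ge0$ on $\partial D$, that is, $|\tau\cdot\nu|\le(x\cdot\nu)/L$. By the Cauchy--Schwarz inequality, \eqref{eq:mor} and Lemma~\ref{lem:source}, the right side of \eqref{eq:green} is at most $CL^{-1}h^{3/2}\|f\|_{L^2}\|g\|$ in modulus. Therefore
\[
\|E\|\le CL^{-1}h^{3/2}\|f\|_{L^2}.
\]
On the other hand, with $t(\bd)=\tau\cdot\bd$ we have $Z[g']=\partial_\tau u[g']-\ii u[(tg)']+\ii u[t'g]$. So \eqref{eq:herg} gives $\|Z[g']\|_{L^2(B_h)}\le Ch^{3/2}\|g\|$, and hence $\|E'\|\le Ch^{3/2}\|f\|_{L^2}$. By \eqref{eq:sob}, $|E(\bd)|\le CL^{-1/2}h^{3/2}\|f\|_{L^2}$ for every $\bd$. This is \eqref{eq:chord}.
\end{proof}

\section{Common nodal sets of convex obstacles}\label{sec:nodal}

We now state the results on $\cN_\cA(D)$. The first two concern its distance from the obstacle, with the convention that the empty set is at infinite distance. They are proved in Section~\ref{sec:near}.

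\begin{theorem}\label{thm:A}
Let $D$ be a convex obstacle, $k>0$ and $\bd\in\Sp$. Then $\dist(\cN_{\{\bd,-\bd\}}(D),D)>0$.
\end{theorem}

\begin{theorem}\label{thm:B}
For every $h_0>0$ there is $\delta>0$, depending only on $h_0$, such that
\[
k\dist(\cN_\cA(D),D)\ge h_0
\]
for every convex obstacle $D$, every $k>0$ and every $\delta$-dense set $\cA$.
\end{theorem}

The third result is global, and is proved in Section~\ref{sec:far}.

\begin{theorem}\label{thm:C}
There is an absolute constant $\delta_1>0$ with the following property. If $k>0$, if $\cA$ is $\delta_1$-dense, and if $D$ and $\tD$ are convex obstacles with $D\subset\inte\tD$, then $\partial\tD\not\subset\cN_\cA(D)$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:A} is proved by comparing two bounds on a vanishing order. Zeros that approach the boundary force a vanishing order greater than one (Lemma~\ref{lem:order}), much as intersecting nodal lines force a high vanishing order in \cite{CDLZ}. The monotonicity formula supplies the opposite bound for one of any two opposite waves (Lemma~\ref{lem:opposite}). The half-plane is the borderline case: there the fields of the two grazing directions vanish identically.
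\end{remark}

\section{Proofs of the theorems in Section~\ref{sec:nodal} near the obstacle}\label{sec:near}

We shall use Wirtinger's inequality in the following form. If $F\in H^1(\Sp)$ vanishes on a $\delta$-dense set, then
\begin{equation}\label{eq:wirt}
\|F'\|\ge\frac\pi\delta\,\|F\| .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:A}}
If the distance were zero, common zeros would accumulate at a point of $\partial D$. The next two lemmas show that this is impossible. In them we take $k=1$, by scaling, and constants may depend on $D$.

\begin{lemma}\label{lem:order}
If the zeros of $u=u(\cdot,\bd)$ in $D^e$ accumulate at $p\in\partial D$, then there is $\varepsilon>0$ such that $|u(x)|\le C|x-p|^{1+\varepsilon}$ near $p$.
\end{lemma}

\begin{proof}
Let $\Theta$ map $\{|\zeta|>1\}$ conformally onto $D^e$ with $\Theta(\infty)=\infty$. It extends to a homeomorphism of the closures. The function $\ell=\log|\Theta^{-1}|$ is positive and harmonic in $D^e$ and vanishes on $\partial D$. Each boundary point is touched by a unit disc lying in $D^e$, and is the vertex of a sector of fixed aperture and radius lying in $D$. The usual barriers give $\mu\in(\frac12,1)$ such that, near $D$,
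\[
c\dist(x,D)\le\ell(x)\le C\dist(x,D)^\mu .
\]
By the lower bound and Koebe's theorem, $|\Theta'(\zeta)|\le4\dist(\Theta(\zeta),D)/(|\zeta|-1)\le C$ near the unit circle. By the upper bound, $|(\Theta^{-1})'|\le C|\nabla\ell|\le C\dist(x,D)^{\mu-1}$. As $\partial D$ is Lipschitz, $\Theta^{-1}$ is H\"older continuous with exponent $\mu$ up to $\partial D$.

Let $\zeta_0=\Theta^{-1}(p)$, and put $U(z)=u(\Theta(\zeta_0e^{-\ii z}))$ for small $z=z_1+\ii z_2$ with $z_2>0$. Then $U$ has finite energy, vanishes for $z_2=0$, and satisfies $|\Delta U|\le C|U|$. Its odd extension belongs to $W^{2,q}$ for all $q<\infty$, and hence to $C^{1,\alpha}$ for all $\alpha<1$, near the origin. Thus
\[
U(z)=z_2\big(\partial_2U(0)+O(|z|^\alpha)\big).
\]
Since zeros with $z_2>0$ accumulate at the origin, $\partial_2U(0)=0$. Therefore $|u(x)|\le C|x-p|^{(1+\alpha)\mu}$, and the exponent exceeds one when $\alpha$ is close to one.
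\end{proof}

\begin{lemma}\label{lem:opposite}
Let $p\in\partial D$ and $\varepsilon>0$. The fields $u(\cdot,\bd)$ and $u(\cdot,-\bd)$ cannot both be $O(|x-p|^{1+\varepsilon})$ as $x\to p$.
\end{lemma}

\begin{proof}
Suppose they are. Choose coordinates with $p=0$ and $D\subset\{x_2\le0\}$. By \eqref{eq:cacc}, there is a sequence of radii $a\to0$ along which both fields satisfy
\begin{equation}\label{eq:small}
\|u(a)\|+a\|u_r(a)\|\le Ca^{1+\varepsilon}.
\end{equation}
Let $\phi(\theta)=\max(\sin\theta,0)$. Let $v$ be the radiating solution outside $D\cup\overline{B_a}$ that vanishes on $\partial D$ and equals $H_1(a)\phi$ on $\partial B_a$. Define $\psi$ and $\Psi$ as in Theorem~\ref{thm:mono} with $\mu=1$, and put $m=\|\Psi\|$. Since $\psi(a)=\phi$ and $\|\phi'\|=\|\phi\|$, that theorem gives
\begin{equation}\label{eq:star}
\|\Psi'\|^2+2\int_a^\infty r\|\psi_r\|^2\dd r+a^2\|\psi_r(a)\|^2\le m^2 .
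\end{equation}

We first bound $m$ from below. Fix $R>1$ with $D\subset B_R$. The flux $\Im\int_{\partial B_r}\bar vv_r\dd s$ is independent of $r>R$. Since $r\,\Im(\overline{H_1}\,\partial_rH_1)=2/\pi$, this means that
\[
\|\psi(r)\|^2+\frac\pi2\,r|H_1(r)|^2\,\Im\int_0^{2\pi}\bar\psi\psi_r\dd\theta=m^2 .
\]
Consequently
\begin{equation}\label{eq:mass}
\big|\,\|\psi(r)\|-m\,\big|\le C\|\psi_r(r)\|\qquad(r>R).
\end{equation}
By \eqref{eq:star} and \eqref{eq:mass}, $\|\psi(r)\|\le Cm$ for some $r\in(R,2R)$. Integrating $\psi_r$ from this radius and using \eqref{eq:star} again, we get
\begin{equation}\label{eq:log}
\|\psi(r)\|\le Cm\big(1+|\log r|\big)^{1/2}\qquad(r\ge a).
\end{equation}
Taking $r=a$ gives $m\ge c\,(1+|\log a|)^{-1/2}$.

Next, $\|v(a)\|\le Ca^{-1}$, and $\|v_r(a)\|\le Ca^{-2}(1+m)$ by \eqref{eq:star}. Hence \eqref{eq:rec2} and \eqref{eq:small} give
\[
|\Psi(\pm\bd)|\le Ca^\varepsilon(1+m)=o(m)\qquad(a\to0).
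\]
By \eqref{eq:star}, $\Psi/m$ is bounded in $H^1(\Sp)$. Along a subsequence it converges, uniformly and weakly in $H^1$, to a function of norm one that vanishes at $\pm\bd$. By \eqref{eq:wirt} with $\delta=\pi$, $\liminf\|\Psi'\|/m\ge1$. So \eqref{eq:star} forces
\[
m^{-2}\int_a^\infty r\|\psi_r\|^2\dd r\to0 .
\]
In view of \eqref{eq:log}, a further subsequence of $\psi/m$ converges weakly in $L^2_{\rm loc}(\R^2\setminus\{0\})$ to a function $\psi_*$ of $\theta$ alone. Outside $\overline{B_R}$ the convergence is locally smooth, by interior elliptic estimates. Hence $\|\psi_*\|=1$ by \eqref{eq:mass}, and $\psi_*''+\psi_*=0$ on $\Sp$ by \eqref{eq:psi}. But $\psi_*$ vanishes in the interior of $D$, and so on an interval of angles. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Suppose the theorem fails for some $h_0$. Then there are convex obstacles $D_j$, wavenumbers $k_j$, $\delta_j$-dense sets $\cA_j$ with $\delta_j\to0$, and points of $\cN_{\cA_j}(D_j)$ within distance $h_0/k_j$ of $D_j$. After a similarity we may assume that the common zero is $y=(0,1)$, that the nearest point of $D_j$ is the origin, and that $k_j\le h_0$. Constants in this proof depend only on $h_0$.

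Let $G_j$ be the radiating solution of
\[
\Delta G_j+k_j^2G_j=-c_j\delta_y\ \text{ in }D_j^e,\qquad G_j=0\ \text{ on }\partial D_j,
\]
where $\delta_y$ is the point mass at $y$ and $c_j>0$ is chosen so that
\begin{equation}\label{eq:norm}
c_j+\|G_j\|_{L^2(B_4)}=1 .
\end{equation}
By \eqref{eq:rec1}, the far-field pattern of $G_j$ vanishes on $-\cA_j$, so it satisfies \eqref{eq:wirt} with $\delta=\delta_j$. We apply Theorem~\ref{thm:mono} twice, for large $j$ and almost every $a>1$. With $\mu=\pi/\delta_j$ it gives
\begin{equation}\label{eq:fast}
\|G_j(a)\|\le\frac{\delta_j}{\pi}\,\|\partial_\theta G_j(a)\| .
\end{equation}
With $\mu=\frac12$ it gives $2\int_a^\infty r\|w_r\|^2\dd r\le\|w_\theta(a)\|^2$ for $w=r^{1/2}e^{-\ii k_jr}G_j$. Hence $\|w(r)\|\le\|w(a)\|+\|w_\theta(a)\|$ whenever $2<a<3<r<6$. Integrating in $a$ and $r$ and using \eqref{eq:cacc}, we find
\[
\|G_j\|_{L^2(3<r<6)}\le C\|G_j\|_{H^1(2<r<3)}\le C\|G_j\|_{L^2(B_4)}\le C .
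\]
By \eqref{eq:cacc} again, $G_j$ is bounded in $H^1(B_5\cap\{|x-y|>\frac14\})$. By interior estimates, the function $G_j+\frac{c_j}{2\pi}\log|x-y|$ is bounded in $H^1(|x-y|<\frac12)$.

Along a subsequence, therefore, $G_j\to G$ in $L^2(B_5)$, $c_j\to c$ and $k_j\to k_*\ge0$. We may also assume that $D_j\cap\overline{B_5}$ converges in the Hausdorff metric to a convex set $K\subset\{x_2\le0\}$ containing the origin. Then $\Delta G+k_*^2G=-c\,\delta_y$ in $B_5\setminus K$, and $G=0$ almost everywhere on $K$. By \eqref{eq:fast}, $G=0$ for $2<r<5$. Every component of $B_5\setminus K$ meets this annulus, because a radial segment leading outwards from a point outside $K$ stays outside $K$. By analyticity, $G=0$ in $B_5\setminus(K\cup\{y\})$. Thus $G=0$ almost everywhere and $c=0$, which contradicts \eqref{eq:norm}. \qed

\section{Proof of Theorem~\ref{thm:C}: nodal curves far from the obstacle}\label{sec:far}

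We take $k=1$ and argue by contradiction. Thus we are given a sequence of $\delta$-dense sets $\cA$ with $\delta\to0$, and of convex obstacles $D\subset\inte\tD$ with $\partial\tD\subset\cN_\cA(D)$. We suppress the index of the sequence and pass to subsequences freely. Limits and the symbol $o(\cdot)$ refer to this sequence. By Theorem~\ref{thm:B},
\[
\dist(\partial\tD,D)\to\infty .
\]
The letter $u$ denotes total fields of $D$. For $\bd\in\cA$, the field $u(\cdot,\bd)$ coincides outside $\tD$ with the total field $\widetilde u(\cdot,\bd)$ of $\tD$, since it solves \eqref{eq:scat} there. So Theorem~\ref{thm:unif} is available for both obstacles.

Let $\Phi(x)=\frac\ii4H_0(|x|)$. We shall test the representation
\begin{equation}\label{eq:rep}
u^s(x)=-\int_{\partial D}\Phi(x-y)\,\partial_\nu u(y)\dd s(y),\qquad x\in\R^2,
\end{equation}
against sources whose waves miss $D$. Put $D^+=\{y;\ \dist(y,D)<1\}$.

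\begin{lemma}\label{lem:test}
Let $\dist(z,D)=h\ge2$. Let $V$ be smooth in $D^+$, and suppose that $V$ and its derivatives of order at most two are bounded there by $A|y-z|^{-4}$. Then
\[
\Big|\int_{\partial D}V\,\partial_\nu u\dd s\Big|\le CAh^{-2}.
\]
\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty(D^+)$ equal to one on $D$, with an absolute bound in $C^2$. The integral equals $\int u\,(\Delta+1)(\chi V)\dd y$. By \eqref{eq:loc}, centred at the point of $D$ nearest to $z$,
\begin{equation}\label{eq:locz}
\|u\|_{L^2(|y-z|<R)}\le CR\qquad(R\ge h).
\end{equation}
The region $R/2\le|y-z|<R$ thus contributes at most $CAR^{-2}$. Summing over $R=h,2h,4h,\dots$ proves the lemma.
\end{proof}

Fix a unit vector $\bn=(n_1,n_2)$ and put $\tau=(n_2,-n_1)$. Let $q$ be a point of $\tD$ at which $x\cdot\bn$ is maximal, and let $h=\dist(q,D)$, so that $h\to\infty$. The next lemma shows that near $q$, on the scale $h$, the two boundaries are parallel lines.

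\begin{lemma}\label{lem:flat}
Along a subsequence, $(D-q)/h$ and $(\tD-q)/h$ converge locally in the Hausdorff sense to
\[
K=\{-\lambda\le x\cdot\bn\le-1\}\quad\text{and}\quad\widetilde K=\{-\widetilde\lambda\le x\cdot\bn\le0\},
\]
respectively, where $1\le\lambda\le\widetilde\lambda\le\infty$.
\end{lemma}

\begin{proof}
\emph{Step 1: a flat point near $q$.} The curve $\partial\tD$ has length at least $2h$ and total curvature $2\pi$. Let $N=\lfloor h^{1/4}\rfloor$. Among $N$ consecutive open arcs of length $N$ starting at $q$, one has total curvature at most $2\pi/N$. Let $q'$ be its midpoint, so that $|q-q'|\le h^{1/2}$. For the rest of the proof we use coordinates in which $q'=0$ and $\tD\subset\{x_2\le0\}$. The arc then contains a graph
\[
x_2=-b(x_1),\qquad|x_1|\le N/3,\qquad0\le b(x_1)\le C|x_1|/N .
\]
By \eqref{eq:loc} for $\tD$, we have $\|\widetilde u\|_{H^1(B_{2R})}\le CR$ for $R\ge1$. For $\bd\in\cA$, the trace theorem and the vanishing of $\widetilde u$ on the graph give
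\[
\int_{-R}^R|u(t,0)|^2\dd t\le CR^2\quad(R\ge1),\qquad
\int_{-R}^R|u(t,0)|^2\dd t\le CR^3/N\quad(1\le R\le N/3).
\]
Consequently, for every fixed Schwartz function $\beta$ on $\R$,
\begin{equation}\label{eq:trace}
\int_\R\beta(t)\,u(t,0)\dd t\to0\qquad\text{uniformly in }\bd\in\cA .
\end{equation}

\emph{Step 2: seen from $q'$, the obstacle $D$ fills the lower half-plane.} For $|\xi|<1$ put $\omega(\xi)=(1-\xi^2)^{1/2}$ and $\eta(\xi)=-(\xi,\omega(\xi))$. Let $I\subset(-1,1)$ be a fixed open interval. We claim that eventually one of the rays $\R_+\eta(\xi)$, $\xi\in I$, meets $D$.

Suppose not. Take $\varphi\in C_c^\infty(I)$ equal to one on a subinterval, and define $\beta$ by $\int\beta(t)e^{\ii\xi t}\dd t=\varphi(\xi)$. Since $\delta\to0$, there is eventually $\bd\in\cA$ with $\varphi(d_1)=1$. For this direction,
\begin{equation}\label{eq:one}
\int_\R\beta(t)\,u^i(t,0)\dd t=1 .
\end{equation}
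By \eqref{eq:rep} and the plane wave expansion of $\Phi$,
\[
\int_\R\beta(t)\,u^s(t,0)\dd t=-\int_{\partial D}V\,\partial_\nu u\dd s,\qquad
V(y)=\frac{\ii}{4\pi}\int\frac{\varphi(\xi)}{\omega(\xi)}\,e^{\ii\eta(\xi)\cdot y}\dd\xi\quad(y_2<0).
\]
The set $D^+$ lies in the lower half-plane. By assumption, its points make an angle bounded away from zero with both $\eta(\xi)$ and $-\eta(\xi)$, for $\xi$ in the support of $\varphi$. So the derivative of the phase is at least $c|y|$ in modulus. Integration by parts shows that $V$ and its derivatives are $O(|y|^{-4})$ on $D^+$, uniformly along the sequence. By Lemma~\ref{lem:test}, $\int\beta(t)u^s(t,0)\dd t\to0$. This contradicts \eqref{eq:trace} and \eqref{eq:one}, and proves the claim.

\emph{Step 3: the limits.} By the claim, there are points $z^\pm\in D$ and numbers $\epsilon\to0$ with $\pm z_1^\pm>0$ and $|z_2^\pm|\le\epsilon|z_1^\pm|$. The segment joining $z^-$ to $z^+$ lies in $D$. It crosses the $x_2$-axis within distance $2\epsilon\min(|z_1^-|,|z_1^+|)$ of the origin. Since $\dist(0,D)=h+o(h)$, it follows that $|z^\pm|/h\to\infty$.

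Pass to a subsequence along which $D/h\to K$ and $\tD/h\to\widetilde K$ and the coordinate frames converge. Let $p$ be the point of $D$ nearest to the origin. The segments from $p/h$ to $z^\pm/h$ converge to two opposite horizontal rays, so $K$ contains a horizontal line. The closed convex sets $K\subset\widetilde K$ are therefore unions of horizontal lines. As $0\in\widetilde K\subset\{x_2\le0\}$ and $\dist(0,K)=1$, their upper boundaries are $x_2=-1$ and $x_2=0$. Finally $q/h\to0$, so the limit of $\bn$ in these coordinates is an exterior normal of $\widetilde K$ at the origin. It must be $(0,1)$.
\end{proof}

Put $\Omega=\inte\tD\setminus D$. By Lemma~\ref{lem:flat}, the rectangle
\[
W_0=\{x;\ |(x-q)\cdot\tau|<h/2,\ \ -3h/4<(x-q)\cdot\bn<-h/4\}
\]
eventually lies in $\Omega$, at distance at least $h/5$ from $D$. We show that it carries a definite amount of energy when it is illuminated.

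\begin{lemma}\label{lem:lower}
Let $\bd\to\bd_*$, where $\bd_*\cdot\bn<0$. Then there is $c>0$ such that eventually
\[
\|u(\cdot,\bd)\|_{L^2(W_0)}\ge ch .
\]
\end{lemma}

\begin{proof}
Choose $\kappa>0$ and $\varphi\in C_c^\infty(\R^2\setminus\{0\})$ such that $\varphi=1$ near $\bd_*$ and $\xi\cdot\bn\le-2\kappa|\xi|$ on the support of $\varphi$. Define the Schwartz function $f$ by $\int f(x)e^{\ii\xi\cdot x}\dd x=\varphi(\xi)$. Then
\[
V(y):=(\Phi*f)(y)=\frac{\ii}{4\pi^2}\int_0^\infty\!\!\int\varphi(\xi)\,e^{-\ii\xi\cdot y-\ii t(|\xi|^2-1)}\dd\xi\dd t .
\]
In the cone $\Sigma=\{y\cdot\bn\le\kappa|y|\}$ we have $|y+2t\xi|\ge c(|y|+t)$ on the support of $\varphi$. Integration by parts in $\xi$ shows that $V$ and its derivatives decay rapidly in $\Sigma$.

Eventually $D^+-z\subset\Sigma$ for all $z\in W_0$. Indeed, let $y\in D^+$. If $|y-z|\ge2h/\kappa$, then $(y-z)\cdot\bn\le h+1\le\kappa|y-z|$, by the choice of $q$. Otherwise $(y-z)\cdot\bn<0$, by Lemma~\ref{lem:flat}. So \eqref{eq:rep} and Lemma~\ref{lem:test} give, uniformly in $z\in W_0$,
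\[
\int_{\R^2}f(x-z)\,u(x)\dd x=e^{\ii\bd\cdot z}-\int_{\partial D}V(y-z)\,\partial_\nu u(y)\dd s(y)=e^{\ii\bd\cdot z}+o(1).
\]
Let $W_1$ be the rectangle concentric with $W_0$ and half its size. For $z\in W_1$, the integral on the left taken over $\R^2\setminus W_0$ is $o(1)$, by \eqref{eq:locz} and the decay of $f$. Young's inequality now yields $\frac12|W_1|^{1/2}\le\|f\|_{L^1}\|u\|_{L^2(W_0)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Choose $\bd\in\cA$ with $\bd\to\bd_*=(0,-1)$, and write $u=u(\cdot,\bd)$. Then $u\in H_0^1(\Omega)$. Let $J=\Im(\bar u\nabla u)$ in $\Omega$ and $J=0$ elsewhere. Test the equation with $\chi\bar u$, for real $\chi\in C_c^\infty(\R^2)$, and take imaginary parts. This shows that $\dv J=0$ in $\R^2$. Hence $J=(\partial_2\sigma,-\partial_1\sigma)$ for some $\sigma\in W^{1,1}_{\rm loc}(\R^2)$. The function $\sigma$ equals a constant $\sigma_{\rm in}$ in $\inte D$ and a constant $\sigma_{\rm out}$ outside $\tD$. The number
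\[
\mathcal J=\sigma_{\rm out}-\sigma_{\rm in}
\]
is the clockwise energy flux around the channel $\Omega$.

Fix $\bn$ with $\bd_*\cdot\bn<0$ and $\bd_*\cdot\tau\ne0$, and let $q$ and $h$ be as above. The set $K$ of Lemma~\ref{lem:flat} contains the line $x\cdot\bn=-1$. So $\inte D$ contains a segment with endpoints $x_0\pm L\tau'$, where
\[
x_0=q-h\bn+o(h),\qquad\tau'\in\Sp,\quad\tau'\to\tau,\qquad L/h\to\infty .
\]
Let $\bn'$ be the anticlockwise rotation of $\tau'$ through a right angle, and consider the rectangle
\[
W=\{x_0+s\tau'+t\bn';\ |s|<h,\ 0<t<2h\}.
\]
Eventually $W$ contains $W_0$, its side $t=0$ lies in $\inte D$, and its side $t=2h$ lies outside $\tD$. Since $J\cdot\tau'=\partial_{\bn'}\sigma$, we obtain
\begin{equation}\label{eq:flux}
2h\mathcal J=\int_{W\cap\Omega}\Im(\bar u\,\partial_{\tau'}u)\dd x
=(\tau'\cdot\bd)\,S^2+\int_{W\cap\Omega}\Im\Big(\bar u\,\big(\partial_{\tau'}u-\ii(\tau'\cdot\bd)u\big)\Big)\dd x,
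\end{equation}
where $S=\|u\|_{L^2(W\cap\Omega)}$. By Lemma~\ref{lem:lower}, $S\ge ch$. By \eqref{eq:chord}, applied in the disc of radius $3h$ about $x_0$, the last integral in \eqref{eq:flux} is at most $CSh(h/L)^{1/2}=o(S^2)$ in modulus. Therefore, along a subsequence, $\mathcal J$ is nonzero and has the sign of $\tau\cdot\bd_*$.

For $\bn=(1,1)/\sqrt2$ we have $\tau\cdot\bd_*=1/\sqrt2$, so $\mathcal J>0$ along a subsequence. For $\bn=(-1,1)/\sqrt2$ we have $\tau\cdot\bd_*=-1/\sqrt2$, so $\mathcal J<0$ along a subsequence of that subsequence. This contradiction proves the theorem.
\end{proof}

\section{Unique identifiability for the inverse obstacle problem}\label{sec:inv}

In this section $D$ and $\tD$ are two sound-soft obstacles, with far-field patterns $u_\infty$ and $\widetilde u_\infty$ at the same wavenumber $k>0$. We assume that
\begin{equation}\label{eq:data}
u_\infty(\hat x,\bd)=\widetilde u_\infty(\hat x,\bd)\qquad\text{for all }\hat x\in\Sp\text{ and }\bd\in\cA .
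\end{equation}

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta_0>0$ with the following property. Let $k>0$ be arbitrary and let $\cA$ be $\delta_0$-dense. If $D$ and $\tD$ are convex obstacles that satisfy \eqref{eq:data}, then $D=\tD$. In particular, any $N_0=\lceil2\pi/\delta_0\rceil$ equally spaced incident directions determine a convex obstacle among all convex obstacles.
\end{theorem}

\begin{theorem}\label{thm:two}
Let $k>0$ and $\bd\in\Sp$ be arbitrary, and let $\cA=\{\bd,-\bd\}$. If a convex obstacle $D$ and an arbitrary obstacle $\tD$ satisfy \eqref{eq:data}, then $\tD\subset D$ or $D\subset\inte\tD$. In particular, $D=\tD$ if the two obstacles have the same area.
\end{theorem}

Both theorems are reduced to Section~\ref{sec:nodal} by the following lemma.

\begin{lemma}\label{lem:alt}
Assume \eqref{eq:data} for a nonempty set $\cA$, and assume that $\dist(\cN_\cA(D),D)>0$. Then either $\tD\subset D$, or $D\subset\inte\tD$ and $\partial\tD\subset\cN_\cA(D)$.
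\end{lemma}

\begin{proof}
Let $\mathbf G$ be the unbounded component of $\R^2\setminus(D\cup\tD)$. By Rellich's lemma and analyticity, $u=\widetilde u$ in $\mathbf G$ for $\bd\in\cA$. The total fields are continuous up to the boundary, and $\partial\mathbf G\setminus D\subset\partial\tD$. Hence $\partial\mathbf G\setminus D\subset\cN_\cA(D)$.

If $D$ and $\tD$ were disjoint, then $\mathbf G=\R^2\setminus(D\cup\tD)$, and the two scattered fields would combine to an entire radiating solution. Such a solution is zero, which contradicts the boundary condition. So $D\cup\tD$ is connected, and hence so is $\partial\mathbf G$. The sets $\partial\mathbf G\cap D$ and $\partial\mathbf G\setminus D$ are at positive distance from each other, so one of them is empty.

If $\partial\mathbf G\subset D$, then the connected set $D^e$ contains $\mathbf G$ and misses $\partial\mathbf G$. Thus $D^e=\mathbf G$ and $\tD\subset D$. If $\partial\mathbf G\cap D=\emptyset$, then $\partial\mathbf G\subset\tD$, and in the same way $\R^2\setminus\tD=\mathbf G$. Thus $D\subset\tD$, and $\partial\tD=\partial\mathbf G$ is contained in $\cN_\cA(D)$.
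\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta_0$ be the smaller of the constant $\delta_1$ of Theorem~\ref{thm:C} and the constant $\delta$ of Theorem~\ref{thm:B} for $h_0=1$. Then Lemma~\ref{lem:alt} applies, and Theorem~\ref{thm:C} excludes its second alternative. Hence $\tD\subset D$. Exchanging the two obstacles gives $D\subset\tD$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
The alternative follows from Theorem~\ref{thm:A} and Lemma~\ref{lem:alt}. An obstacle is the closure of its interior, so a strict inclusion makes the areas different.
\end{proof}

\begin{corollary}
If two different convex obstacles satisfy \eqref{eq:data} with $\cA=\{\bd,-\bd\}$, then one lies in the interior of the other, and the outer one has a real analytic boundary. Hence two far-field patterns, together with a single boundary point, or the perimeter, or the width in one direction, determine a convex obstacle among all convex obstacles.
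\end{corollary}

\begin{proof}
We may assume that $\tD\not\subset D$. Then $D\subset\inte\tD$ by Theorem~\ref{thm:two}. The fields $u(\cdot,\pm\bd)$ are analytic near $\partial\tD$, vanish on it, and agree outside $\tD$ with the total fields of $\tD$. By Lemma~\ref{lem:opposite} for $\tD$, their gradients do not both vanish at any point of $\partial\tD$. So $\partial\tD$ is locally a regular zero curve of a real analytic function. The last assertion follows from the strict inclusion.
\end{proof}

\begin{remark}
Far-field patterns are analytic, so it is enough to have \eqref{eq:data} for $\hat x$ in an open arc. By the reciprocity relation $u_\infty(\hat x,\bd)=u_\infty(-\bd,-\hat x)$, Theorem~\ref{thm:main} also holds with $N_0$ equally spaced observation directions and an open arc of incident directions.
\end{remark}

\begin{remark}
We have not determined the least admissible $N_0$. By the corollary, only strictly nested pairs can require more than two waves. Theorem~\ref{thm:main} needs both obstacles to be convex, since the flatness of $\partial\tD$ and the estimate \eqref{eq:loc} for $\tD$ enter Lemma~\ref{lem:flat}. The restriction to the plane enters through \eqref{eq:sob} and \eqref{eq:wirt}, which have no counterpart on $\mathbb S^2$. We make no claim about three dimensions or about other boundary conditions.
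\end{remark}

\end{document}
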